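# A Constant Number of Goods Suffices: Efficient Approximation Schemes for Optimal Multi-Item Mechanisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller has $n$ items and one buyer, additive or unit-demand, whose item values are independent and otherwise arbitrary. We prove that the items can be merged into a number of goods depending only on $\varepsilon$, so that a menu over these goods, together with at most one posted price per item, earns a $1-\varepsilon$ fraction of the optimal revenue. This gives the first polynomial-time approximation schemes for the optimal randomized mechanism, for either type of buyer, and for the optimal deterministic mechanism for an additive buyer. The degree of the polynomial does not depend on $\varepsilon$. We also show that the menu size needed for a $1-\varepsilon$ fraction of the optimal revenue is $(1-\varepsilon+o(1))n$. The previous upper bound was exponential.

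## 1. Introduction

We study four settings: the buyer is additive or unit-demand, and mechanisms are randomized or deterministic. In each, $\mathrm{OPT}$ is the supremum revenue over all truthful, individually rational mechanisms of that kind. For a unit-demand buyer these are the optimal lottery pricing and the optimal item pricing. Exact optimization is intractable in all four settings [DDT, CMPY, CDO+, CDP+]. The basic question is how close to $\mathrm{OPT}$ an efficiently computable, succinct mechanism can come.

### Previous results

**Unit-demand buyer.** Item pricing gives a polynomial-time 4-approximation to the optimal lottery pricing [CHK, CHMS, CMS]. Jin and Lu [JL] improved the factor to 3 and showed that 3 is tight for their mechanism against the standard duality benchmark. Kothari, Mohan, Schvartzman, Singla and Weinberg [KMSSW] gave a quasi-polynomial-time approximation scheme. Their Open Question 1 asks for a polynomial-time scheme (PTAS). For the optimal item pricing, a PTAS is due to Bowers, Garbea, Pountourakis and Taggart [BGPT], improving on [CD].

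**Additive buyer.** The better of separate selling and grand bundling is a 6-approximation [BILW]. This factor was improved to 5.2 [MS], and recently to 2.645 [H] and 2.5 [GH]. There is a PTAS for monotone-hazard-rate values [CH], and one for the best partition mechanism [R]. There are quasi-polynomial schemes for i.i.d. values and for supports of constant size [KMSSW]. Open Question 1 of [KMSSW] also asks whether general independent values admit even a subexponential-time scheme.

**Menu size.** Babaioff, Gonczarowski and Nisan [BGN] showed that $(\log n/\varepsilon)^{O(n)}$ menu options suffice to earn $(1-\varepsilon)\mathrm{OPT}$ from an additive buyer. Their Open Problem 1.6 asks whether polynomially many suffice.

### New results

To *merge* a group of items is to treat it as one good. An additive buyer who receives this good gets all of its items, and a unit-demand buyer takes his favorite. The following theorems hold in each of the four settings, for every $\varepsilon\in(0,1)$.

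**Theorem 1 (merging).** There is a number $K(\varepsilon)$ with the following property. For any number of independent items with $\mathrm{OPT}<\infty$, there are a partition of the items into at most $K(\varepsilon)$ groups and a menu with revenue at least $(1-\varepsilon)\mathrm{OPT}$ that consists of

- at most $K(\varepsilon)$ options over the merged goods, and
- for each item, at most one option selling that item alone at a posted price.

**Theorem 2 (efficient PTAS).** Suppose the distributions are given as finite lists of rational values and probabilities. A deterministic algorithm computes such a menu in time $f(\varepsilon)$ times a fixed polynomial in the input length.

Let $C(n,\varepsilon)$ be the least number of non-null options that suffices to earn $(1-\varepsilon)\mathrm{OPT}$ on every instance with $n$ independent items and finite $\mathrm{OPT}$. As in [KMSSW], an option here is a price together with a lottery over sets of items.

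**Theorem 3 (menu size).** We have $(1-\varepsilon)n\le C(n,\varepsilon)\le n+K(\varepsilon)$. For fixed $\varepsilon$, $C(n,\varepsilon)=(1-\varepsilon+o(1))n$.

These theorems answer Open Question 1 of [KMSSW] for unit-demand and additive buyers, and Open Problem 1.6 of [BGN]. The existence of a PTAS is new in three of the four settings. The fourth, item pricing, follows from the same proof. Our bounds on $K$ and $f$ are towers of exponentials of fixed height, so the algorithm is not practical.

### The idea

We form groups that rarely contain an unusually high value, called a *spike*, and in which the position of a spike says almost nothing about its height. A seller of the merged goods can then simulate any mechanism for the original items. She samples the ordinary *background* values herself and picks a random representative in each group. She adds the reported spike to the representative, and allocates the group as the representative would be allocated. This simulation is exactly truthful.

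The difficulty is to keep the revenue that the original mechanism earns from background values. For an additive buyer, we do so by picking the representative with probability proportional to its background value. For a unit-demand buyer, we move all remaining allocation probability to a reserve group whose value dominates the background.

This simulation and the groupings that support it are the new ingredients. Lemma 4 is the standard price-discounting argument [BBHM, CHK]. Section 3 follows the treatment of very high values in [BGN, KMSSW], with a self-contained proof. Grouping similar items appears in [R, BGN] for restricted classes of mechanisms, and in [KMSSW] as a way to create symmetry.

## 2. Preliminaries

The values $V=(V_1,\dots,V_n)$ are independent and nonnegative.

- For an additive buyer, $\|\cdot\|$ is the $\ell_1$ norm and allocations are vectors $x\in[0,1]^n$.
- For a unit-demand buyer, $\|\cdot\|$ is the $\ell_\infty$ norm and allocations satisfy $x\ge0$ and $\sum_i x_i\le1$.

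In the deterministic settings, allocations must be integral. Every construction below preserves integrality. In all settings $|x\cdot v|\le\|v\|$.

We write $v\wedge t$ for the coordinatewise minimum, $v|_g$ for the restriction of $v$ to a set $g$, and $a(g)=\sum_{i\in g}a_i$. Constants in $O(\cdot)$ are absolute. We assume $1/\varepsilon\ge4$ is an integer and prove guarantees of $1-O(\varepsilon)$, which suffices.

A *menu* $M$ is a closed set of options $(x,p)$ with $p\ge0$ that contains $(0,0)$. Type $v$ chooses an option $(x(v),p(v))$ maximizing $x\cdot v-p$. Ties are broken toward the highest price and then lexicographically. The resulting utility $u(v)$ is convex with subgradient $x(v)$, and $p(v)\le\|v\|$. Put $\mathrm{Rev}(M,V)=\mathbb E\,p(V)$. It is standard that $\mathrm{OPT}=\sup_M\mathrm{Rev}(M,V)$ [HN]. Deleting options does not change the payment of a type whose choice is kept.

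**Lifting.** For a partition $\mathcal G$ of the items, the merged type is $v^{\mathcal G}=(\|v|_g\|)_{g\in\mathcal G}$. A menu on the groups *lifts* to a menu on the items. For an additive buyer, the option $(x,p)$ gives each item of $g$ with probability $x_g$. For a unit-demand buyer, it becomes all the options $(\sum_g x_ge_{i_g},p)$ with $i_g\in g$. An empty group has value zero and is ignored. In the lifted menu, $v$ pays exactly what $v^{\mathcal G}$ pays in the menu on groups.

**Distance.** For random vectors, let
$$d(X,X')=\inf\ \mathbb E\min\{1,\|X-X'\|\},$$
where the infimum is over couplings. This is a metric on laws. It is at most the total variation distance $\mathrm{TV}$, it is subadditive over independent blocks of coordinates, and it does not increase under merging.

**Lemma 4 (discounting).** Let $M$ have prices at most $2P$, where $P\ge1$. Let $M^-$ be $M$ with all prices multiplied by $1-\varepsilon/P$. Then
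$$\mathrm{Rev}(M^-,X')\ge\mathrm{Rev}(M,X)-2\varepsilon-(2P/\varepsilon)\,d(X,X').$$

*Proof.* Put $\theta=\varepsilon/P$. Suppose $v$ chooses $(x,p)$ from $M$ and $v'$ chooses $(x',(1-\theta)p')$ from $M^-$. Adding the two optimality inequalities gives
$$\theta(p-p')\le(x-x')\cdot(v-v')\le2\|v-v'\|.$$
Also $p-p'\le2P\le2/\theta$. Hence $p-p'\le(2/\theta)\min\{1,\|v-v'\|\}$. The discount itself costs at most $2P\theta=2\varepsilon$. ∎

The same inequality with $v=v'$ shows that an arbitrarily small final discount makes our guarantees hold under every tie-breaking rule.

**Scale.** Call $r>0$ *large* if
$$\sum_i\sup_{t\ge r}t\Pr[V_i\ge t]\le r\qquad\text{and}\qquad\mathbb E\|V\wedge r\|\le r.$$

**Lemma 5.** If $r$ is not large, then $\mathrm{OPT}\ge r/16$.

*Proof.* Suppose the first condition fails. Choose $t_i\ge r$ with $\sum_it_iq_i>r$, where $q_i=\Pr[V_i\ge t_i]$. If some $q_i\ge1/4$, selling that item alone earns at least $r/4$.

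Otherwise there is a set $J$ with $q(J)\le1/2$ and $\sum_{i\in J}t_iq_i\ge r/4$. Take all items if $q([n])\le1/2$, and otherwise add items until $q(J)\ge1/4$. Offer $(e_i,t_i)$ for $i\in J$. Item $i$ is the only affordable one with probability at least $q_i/2$, so the revenue is at least $r/8$.

If the second condition fails, the buyer is additive. Then $S=\|V\wedge r\|/r$ has mean $m>1$ and $\mathbb ES^2\le m^2+m\le2m^2$. The Paley–Zygmund inequality gives $\Pr[S>1/2]\ge1/8$. So the grand bundle at price $r/2$ earns at least $r/16$. ∎

We may assume $V$ is not almost surely zero. Then sufficiently small $r$ are not large, while every $r>16\,\mathrm{OPT}$ is. So we can rescale by a power of two so that $1$ is large and $1/2$ is not. For finite input, this power is found by polynomially many halvings, starting above the sum of the largest values. From now on, for all $t\ge1$,
$$\mathrm{OPT}\ge\tfrac1{32},\qquad\sum_i\Pr[V_i\ge t]\le\tfrac1t,\qquad\mathbb E\|V\wedge t\|\le1+\ln t.\tag{1}$$
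The last bound follows from $\mathbb E\|V\wedge1\|\le1$ by integrating the middle one.

## 3. Very high values

Let $P_0=\varepsilon^{-2}$ and $P_{j+1}=P_j^5$. The *caps* are the numbers $P_j$ with $0\le j<1/\varepsilon$. For a cap $P$, define
$$H=P^2,\qquad W=V\wedge H,\qquad\tau_i=\sup_{t\ge H}t\Pr[V_i\ge t].$$
Then $\sum_i\tau_i\le1$ and $\mathbb E\|W\|\le1+\ln H\le P$.

For a menu $M$ with bounded prices, let $y_i(M)$ be the largest probability with which an option allocates item $i$. Define
$$\Phi(M,X)=\mathrm{Rev}(M,X)+\sum_i\tau_i\,(1-y_i(M)).$$
For menus on groups, define $\Phi$ in the same way with coefficients $\tau(g)$. Lifting preserves $\Phi$. Discounting does not change allocations, so Lemma 4 also holds with $\Phi$ in place of $\mathrm{Rev}$.

**Lemma 6.**

(a) For every menu $M$ there are a cap $P$ and a menu $M'$ with prices at most $P$ such that $\Phi(M',W)\ge(1-\varepsilon)\mathrm{Rev}(M,V)-\varepsilon$.

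(b) Let $P$ be a cap and let $M$ have prices at most $2P$. Adding at most one posted price per item gives a menu whose revenue on $V$ is at least $\Phi(M,W)-4\varepsilon$.

*Proof.* Let $\mathcal E$ be the event $\max_iV_i<H$. On this event $V=W$.

(a) By pigeonhole, some cap satisfies $\mathbb E[p(V);\,P<p(V)\le P^5]\le\varepsilon\,\mathrm{Rev}(M,V)$. Let $M'$ consist of the options of price at most $P$, and write $y_i=y_i(M')$.

On $\mathcal E$, payments of at most $P$ contribute at most $\mathrm{Rev}(M',W)$. Payments above $P^5$ contribute at most $\mathbb E\|W\|^2/P^5\le2H^2/P^5=2/P$. In the additive case, this uses $\mathrm{Var}\|W\|\le H\,\mathbb E\|W\|$.

Outside $\mathcal E$, some $i$ has $V_i\ge\max\{H,\max_{k\ne i}V_k\}$. Fix $i$ and $V_{-i}=v_{-i}$, and call this threshold $t_0$. View $u,x_i,p$ as functions of $t=v_i$, and set
$$\psi(t)=t\,x_i(t)-u(t)+\|v_{-i}\|.$$
Then $\psi\ge p\ge0$, and $\psi$ is nondecreasing by convexity of $u$. We have $\Pr[V_i\ge t]\le\tau_i/t$ for $t\ge t_0$, and $(u/t)'=(tx_i-u)/t^2$ almost everywhere. Therefore
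$$\mathbb E[p(V_i);V_i\ge t_0]\le\tau_i\int_{t_0}^\infty\frac{\psi(t)}{t^2}\,dt\le\tau_i\Big(1-\frac{u(t_0)}{t_0}+\frac{\|v_{-i}\|}{t_0}\Big).$$
Now $u(t_0)\ge y_it_0-P$ and $\|v_{-i}\|/t_0\le\|v_{-i}\wedge H\|/H$. Average over $v_{-i}$ and sum over $i$. The revenue outside $\mathcal E$ is then at most $\sum_i\tau_i(1-y_i)+2/P$. Since $4/P\le\varepsilon$, part (a) follows.

(b) Write $y_i=y_i(M)$. Choose $t_i\ge H$ with $t_i\Pr[V_i\ge t_i]\ge(1-\varepsilon)\tau_i$. Whenever $1-y_i\ge2\varepsilon$, add the option $(e_i,(1-y_i-\varepsilon)t_i)$.

Every new price is at least $\varepsilon H\ge2P$, so no type pays less than before. By (1), the revenue on $\mathcal E$ is at least $\mathrm{Rev}(M,W)-2P/H$.

The events $\mathcal E_i=\{V_i\ge t_i,\ \|V_{-i}\|<\varepsilon H\}$ are disjoint from each other and from $\mathcal E$. Markov's inequality for $\|W\|$ gives $\Pr[\|V_{-i}\|\ge\varepsilon H]\le P/(\varepsilon H)\le\varepsilon$.

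Suppose the option for $i$ was added. On $\mathcal E_i$ it gives utility at least $y_iV_i+\varepsilon H$. Every other option gives at most $y_iV_i+\|V_{-i}\|$, so the buyer chooses the new one. Thus $\mathcal E_i$ contributes at least
$$(1-\varepsilon)^2\tau_i(1-y_i-\varepsilon)\ge\tau_i(1-y_i-3\varepsilon).$$
If the option was not added, the right side is nonpositive and is still a lower bound. Summing proves (b). ∎

## 4. Simulation on merged goods

Fix a cap $P$ and put $\eta=\varepsilon^2/P$. By Lemma 4, a distance of $O(\eta)$ costs only $O(\varepsilon)$.

A *model* consists of:

- a partition $\mathcal G$ of the items, with a distinguished and possibly empty *reserve group* $D$;
- a vector $c\in\mathbb R_+^{\mathcal G}$ with $\|c\|\le2$;
- a random vector $Z\in\mathbb R_+^{\mathcal G}$ with finite support and $Z_D=0$;
- a random pair $(A,I)$ independent of $Z$, where $A\in\mathbb R_+^n$ and $I_g\in g$ for each $g\ne D$.

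Its *item type* and *group type* are
$$\widetilde W=A+\sum_{g\ne D}Z_g\,e_{I_g},\qquad Y=c+Z.$$
An item allocation $x$ induces a feasible group allocation $x^I$. For $g\ne D$, put $x^I_g=x_{I_g}$. Put $x^I_D=0$ for an additive buyer, and $x^I_D=1-\sum_{g\ne D}x_{I_g}$ for a unit-demand buyer.

**Proposition 7.** There is a model in which $|\mathcal G|$ and $|\operatorname{supp}Y|$ are bounded in terms of $\varepsilon$ alone, and:

- **(M1)** $d(W,\widetilde W)=O(\eta)$.
- **(M2)** $d(\widetilde W^{\mathcal G},Y)=O(\eta)$.
- **(M3)** $\tau(D)+\sum_{g\ne D}\sum_{i\in g}\big|\tau_i-\tau(g)\Pr[I_g=i]\big|=O(\eta)$.
- **(M4)** For every measurable allocation rule $x$, $\ \mathbb E[x(\widetilde W)\cdot A]\le\mathbb E[x(\widetilde W)^I\cdot c]+O(\eta)$.

For finite input, $\mathcal G$ and the law of $Y$ can be computed within the time bound of Theorem 2.

Sections 5–7 prove this proposition. We first deduce Theorems 1 and 2 from it.

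**Lemma 8 (simulation).** For every menu $M$ on the items with prices at most $P$, there is a menu $N$ on the groups with prices at most $2P$ such that $\Phi(N,Y)\ge\Phi(M,\widetilde W)-O(\eta)$.

*Proof.* Let $(x(\cdot),p(\cdot))$ be the choice rule of $M$, and fix an outcome of $(A,I)$. For $z\in\operatorname{supp}Z$, put $v^z=A+\sum_{g\ne D}z_ge_{I_g}$. Create a group option with allocation $x(v^z)^I$ and price
$$\hat p(z)=p(v^z)-x(v^z)\cdot A+x(v^z)^I\cdot c\ \le\ P+2\ \le\ 2P.$$
For $z'\in\operatorname{supp}Z$, the utility of group type $c+z'$ for this option is
$$x(v^z)^I\cdot(c+z')-\hat p(z)=x(v^z)\cdot v^{z'}-p(v^z).$$
The right side is the utility of item type $v^{z'}$ for the choice of $v^z$ in $M$. It is therefore maximized at $z=z'$, where it is nonnegative.

Let $N$ consist of $(0,0)$ and the created options with nonnegative price. Type $c+z$ pays at least $\hat p(z)$ in $N$. Also $y_g(N)\le y_{I_g}(M)$ for $g\ne D$. Hence
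$$\Phi(N,Y)\ge\mathbb E_Z\,\hat p(Z)+\sum_{g\ne D}\tau(g)\big(1-y_{I_g}(M)\big).$$
Average the right side over $(A,I)$, which is independent of $Z$. By (M4), the first term averages to at least $\mathrm{Rev}(M,\widetilde W)-O(\eta)$. By (M3), the second averages to at least $\sum_i\tau_i(1-y_i(M))-O(\eta)$. Some outcome of $(A,I)$ is at least as good as the average. ∎

**Proof of Theorems 1 and 2.** For each cap $P$, take the model of Proposition 7. Solve the following program, whose variables are a group allocation $x(s)$ and a price $p(s)\in[0,2P]$ for each $s\in\operatorname{supp}Y$, and numbers $y_g\in[0,1]$:
$$
\begin{aligned}
\text{maximize}\quad&\mathbb E\,p(Y)+\sum_g\tau(g)(1-y_g)\\
\text{subject to}\quad&x(s)\cdot s-p(s)\ge\max\{0,\ x(s')\cdot s-p(s')\}&&\text{for all }s,s',\\
&x_g(s)\le y_g&&\text{for all }s,g.
\end{aligned}
$$
This is a linear program whose dimensions are bounded in terms of $\varepsilon$. In the deterministic settings, enumerate the boundedly many integral rules $x(\cdot)$ and solve the remaining linear program for each.

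Every menu $N$ with prices at most $2P$ gives a feasible solution of value $\Phi(N,Y)$. Every feasible solution gives a menu with at most $|\operatorname{supp}Y|$ non-null options whose $\Phi$ is at least the value of that solution.

Let $\Phi^*$ be the largest optimal value over all caps. Start with a menu of revenue at least $\mathrm{OPT}-\varepsilon$. Apply Lemma 6(a), then Lemma 4 with (M1), then Lemma 8. This gives
$$\Phi^*\ge(1-\varepsilon)\mathrm{OPT}-O(\varepsilon).$$

Now take the cap and the menu $N$ attaining $\Phi^*$. By (M1) and (M2), $d(W^{\mathcal G},Y)=O(\eta)$. Lemma 4 gives $\Phi(N^-,W^{\mathcal G})\ge\Phi^*-O(\varepsilon)$. Lift $N^-$ and add the posted prices of Lemma 6(b). The resulting revenue on $V$ is at least $\Phi^*-O(\varepsilon)$, which is at least $(1-O(\varepsilon))\mathrm{OPT}$ by (1).

This menu has the form stated in Theorem 1. The algorithm outputs $\mathcal G$, $N^-$ and the posted prices. For finite input, every nonzero $\tau_i$ is attained at a support point, so all steps take the stated time. ∎

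## 5. The grouping lemma

Let $\ell\ge1$ and $\Lambda\ge\ell+1$ be integers. Put
$$\gamma=\Lambda^{-4\ell-8},\qquad\kappa=\kappa(\Lambda,\ell)=\gamma^4.$$
Let $\mathcal L$ be a set of at most $\ell$ *spike levels*, and let $J$ be a set of items.

Suppose that independent variables $X_i$, $i\in J$, are generated as follows. Draw a *background* $B_i\ge0$. Then, independently of $B_i$, overwrite it by the level $a\in\mathcal L$ with probability $\pi_{i,a}$. Put $\pi_i=\sum_a\pi_{i,a}$. Each item also has a *mark* $h_i=h_i(B_i)\in[0,\kappa]$ and a *weight* $w_i=\mathbb Eh_i$. Assume that
$$w(J)\le\Lambda\qquad\text{and}\qquad\pi_i+\tau_i\le\Lambda w_i\quad(i\in J).\tag{2}$$

For a group $g\subseteq J$ with $w(g)>0$ and $\pi(g)\le1$, define
$$S_g=\frac{h(g)}{w(g)},\qquad\lambda_{g,a}=\sum_{i\in g}\pi_{i,a},\qquad\lambda_g=\pi(g).$$
Given the backgrounds, choose the *representative* $I_g=i\in g$ with probability $h_i/h(g)$. If $S_g=0$, choose the first item of $g$.

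Define the *planted vector* $\widehat X|_g$ by starting from $B|_g$ and overwriting coordinate $I_g$ by $a$ with probability $\lambda_{g,a}$. This choice is independent of the backgrounds and the representative. Different groups use independent randomness.

**Lemma 9.** The set $J$ can be partitioned into a remainder $R$ and at most $\Lambda/\gamma$ groups such that:

- **(G1)** $w(R)+\pi(R)+\tau(R)\le1/\Lambda$, and every group has $0<w(g)\le1$ and $\lambda_g\le\Lambda^{-3}$.
- **(G2)** $\sum_g\mathbb E|S_g-1|\le1/\Lambda$.
- **(G3)** $\sum_g\mathrm{TV}(X|_g,\widehat X|_g)\le3/\Lambda$.
- **(G4)** $\sum_g\sum_{i\in g}\big|\tau_i-\tau(g)\Pr[I_g=i]\big|\le2/\Lambda$.

*Proof.* Put the items of weight zero in $R$. Give each other item the profile
$$\varphi_i=\big(\tau_i,(\pi_{i,a})_{a\in\mathcal L}\big)/w_i\ \in[0,\Lambda]^{|\mathcal L|+1}.$$
Cut this box into at most $\Lambda^{4\ell+4}$ cubes of side $\Lambda^{-3}$. Within each cube, greedily form groups of weight in $[\gamma,2\gamma]$. This is possible because $w_i\le\kappa\le\gamma$. Put the leftover items, of weight less than $\gamma$ per cube, in $R$.

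Then $w(R)\le\Lambda^{-4}$, and each group has $\lambda_g+\tau(g)\le2\gamma\Lambda\le\Lambda^{-3}$. With (2), this proves (G1) and the bound on the number of groups.

We have $\mathbb ES_g=1$ and $\mathrm{Var}\,S_g\le\kappa/w(g)\le\gamma^3$. Thus $\sum_g\mathbb E|S_g-1|\le(\Lambda/\gamma)\gamma^{3/2}\le1/\Lambda$, which is (G2).

Fix a group $g$ and let $\alpha_i=w_i/w(g)$. The average $\sum_{i\in g}\alpha_i\varphi_i$ lies in the group's cube, whose $\ell_1$ diameter is at most $\Lambda^{-2}$. Hence
$$\sum_{i\in g}\Big(|\tau_i-\alpha_i\tau(g)|+\sum_a|\pi_{i,a}-\alpha_i\lambda_{g,a}|\Big)\le w(g)\Lambda^{-2}.\tag{3}$$

Let $Q$ be the law of $B|_g$, and consider the probability measure
$$\mu(db,i)=Q(db)\,h_i(b_i)/w(g).$$
The actual law of $(B|_g,I_g)$ has $w(g)S_g$ in place of $w(g)$ wherever $S_g>0$. Summing over $i$ shows that its $L^1$ distance from $\mu$ is $\mathbb E|S_g-1|$; the event $S_g=0$ contributes exactly its probability. Under $\mu$ the index has law $\alpha$. So
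$$\sum_{i\in g}|\Pr[I_g=i]-\alpha_i|\le\mathbb E|S_g-1|.$$
Together with (3), (G2) and $\tau(g)\le1$, this proves (G4).

For (G3), let $Q_{i,a}$ be the law of $B|_g$ with coordinate $i$ overwritten by $a$. We pass from $X|_g$ to $\widehat X|_g$ in three steps.

1. In $X|_g$, nothing is overwritten with probability at least $1-\lambda_g$. Only $i$ is overwritten, by $a$, with probability at least $(1-\lambda_g)\pi_{i,a}$. So the law of $X|_g$ is within total variation $\lambda_g^2$ of $(1-\lambda_g)Q+\sum_{i,a}\pi_{i,a}Q_{i,a}$.
2. By (3), replacing $\pi_{i,a}$ by $\alpha_i\lambda_{g,a}$ costs at most $w(g)\Lambda^{-2}$.
3. The law $\sum_i\alpha_iQ_{i,a}$ arises by drawing $(b,i)$ from $\mu$ and overwriting $b_i$ by $a$. Indeed, given $i$, the measure $\mu$ changes only the law of the coordinate being overwritten. Replacing $\mu$ by the actual law of $(B|_g,I_g)$ costs at most $\mathbb E|S_g-1|$ and yields the law of $\widehat X|_g$.

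Each of the three errors sums over groups to at most $1/\Lambda$. For the first, use $\lambda_g\le\Lambda^{-3}$ and $\sum_g\lambda_g\le\Lambda^2$. ∎

We call the groups produced by Lemma 9 *regular*.

In both constructions below, $X$ is a coordinatewise approximation of $W$, and boundedly many items are declared *big*. A big item $i$ forms its own group $g$, with $I_g=i$, $A_i=c_g=0$ and $Z_g=X_i$. Once $W$ has been replaced by $X$, such a group contributes no error. Distinct groups are always independent.

## 6. Proposition 7 for an additive buyer

**A gap between spikes and background.** Put $\delta_0=1$. Given $\delta_k$, let $\mathcal L_k$ consist of the numbers $\delta_k(1+\eta/H)^m$, $m=0,1,\dots$, that are at most $H$. Put
$$\ell_k=|\mathcal L_k|,\qquad\Lambda_k=\ell_k+\lceil1/(\eta\delta_k)\rceil,\qquad\delta_{k+1}=\tfrac12\kappa(\Lambda_k,\ell_k)<\eta\delta_k.$$
By (1), $\sum_i\mathbb E[W_i\wedge1]\le1$. So some $k<1/\eta$ satisfies
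$$\sum_i\mathbb E[W_i;\ \delta_{k+1}<W_i\le\delta_k]\le\eta.\tag{4}$$
Fix this $k$. Write $\delta=\delta_k$ and $\delta'=\delta_{k+1}$, and drop the index from $\mathcal L,\ell,\Lambda$. Note that $1/\Lambda\le\eta$.

**Rounding.** Let $\pi_i=\Pr[W_i>\delta]$ and $s_i=\eta\delta(\pi_i+\tau_i)$. Since $\delta\sum_i\pi_i\le1$, we have $\sum_is_i\le2\eta$. Call $i$ big if $s_i>\delta'$. There are at most $2\eta/\delta'$ big items. Let $J$ be the set of other items.

Define $X_i$ as follows.

- If $W_i>\delta$, round $W_i$ down to $\mathcal L$. This defines the probabilities $\pi_{i,a}$.
- If $W_i\le\delta$ and $i\in J$, put $X_i=s_i+W_i\mathbf 1[W_i\le\delta']$.
- If $W_i\le\delta$ and $i$ is big, put $X_i=0$.

Rounding changes $W$ by at most $(\eta/H)\,\mathbb E\|W\|\le\eta$ in expectation. Deleting the values in the gap costs at most $\eta$ by (4). The remaining change in coordinate $i$ is at most $s_i$. Hence $\mathbb E\|W-X\|\le4\eta$.

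**Grouping.** For $i\in J$ we have $\pi_i\le\delta'/(\eta\delta)<1$. Let $B_i$ have the law of $X_i$ given $W_i\le\delta$. Take the mark to be the background itself:
$$h_i=B_i\le2\delta'=\kappa(\Lambda,\ell).$$
Since $w_i\ge s_i$, we have $\pi_i+\tau_i\le\Lambda w_i$. Also
$$w_i-s_i=(1-\pi_i)(w_i-s_i)+\pi_i(w_i-s_i)\le\mathbb E[W_i;W_i\le\delta']+\pi_i\delta'\le\mathbb E[W_i\wedge1].$$
Thus $w(J)\le1+2\eta\le2$, and (2) holds. Apply Lemma 9.

**The model.** Let $D=R$, with $A|_D=0$ and $c_D=0$. For a regular group $g$, take $A|_g=B|_g$, the representative $I_g$ of Section 5, and $c_g=w(g)$. Let $Z_g$ equal $a$ with probability $\lambda_{g,a}$, and $0$ otherwise. Then $\|c\|\le2$. The number of groups and the support size of each $Z_g$ are bounded in terms of $\varepsilon$.

**(M1).** On a regular group, $\widetilde W$ adds the spike to coordinate $I_g$, whereas $\widehat X$ overwrites that coordinate. The expected difference is at most $\lambda_gw(g)$, and these bounds sum to at most $2\Lambda^{-3}$. On the remainder, $d(X|_R,0)\le\pi(R)+w(R)\le\eta$. Combine these bounds with (G3) and $\mathbb E\|W-X\|\le4\eta$.

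**(M2).** On a regular group, $\widetilde W^{\mathcal G}_g-Y_g=w(g)(S_g-1)$. On the other groups the difference is zero. Apply (G2).

**(M3).** This follows from (G1) and (G4).

**(M4).** Write $x=x(\widetilde W)$ and fix a regular group $g$. Let $\mathcal F$ be generated by $A$, $Z$ and all representatives other than $I_g$. On the event $Z_g=0$, the vector $\widetilde W$ does not depend on $I_g$, so $x$ is determined by $\mathcal F$. Since $I_g$ is chosen in proportion to the backgrounds, on this event
$$\sum_{i\in g}x_iB_i=w(g)S_g\,\mathbb E[x_{I_g}\mid\mathcal F]\le c_g\,\mathbb E[x_{I_g}\mid\mathcal F]+|S_g-1|.$$
The event $Z_g>0$ is independent of $B$, so it contributes at most $\lambda_gw(g)$ to $\mathbb E\sum_{i\in g}x_iB_i$. Taking expectations and summing over regular groups gives
$$\mathbb E[x\cdot A]\le\mathbb E[x^I\cdot c]+\Lambda^{-1}+2\Lambda^{-3}.$$

## 7. Proposition 7 for a unit-demand buyer

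Round $W_i$ down to a multiple $X_i$ of $\eta$, so that $\|W-X\|\le\eta$. Put $\ell=H/\eta$. For $0\le k\le\ell$, define
$$q_{i,k}=\Pr[X_i=k\eta],\qquad m_k=\sum_iq_{i,k},\qquad\sigma_k=1+\sum_{j>k}m_j.$$

**The reserve.** Let $b$ be the largest $k\ge1$ with $m_k\ge4\eta^{-2}\sigma_k$, or $b=0$ if there is none. By (1), $m_k\le1$ whenever $k\eta\ge1$, so $b\eta<1$. For $k>b$ we have $\sigma_{k-1}\le(1+4\eta^{-2})\sigma_k$. Therefore the weights
$$w_i=\tau_i+\Pr[X_i>b\eta]\qquad\text{satisfy}\qquad w([n])\le\sigma_b\le(1+4\eta^{-2})^\ell.$$

If $b>0$, greedily form disjoint sets of items, each with $\sum_iq_{i,b}\in[1/\eta,2/\eta]$. We obtain at least $(m_b-1/\eta)\eta/2\ge\sigma_b/\eta$ such sets. The lightest one, $D_0$, has $w(D_0)\le\eta$. With probability at least $1-e^{-1/\eta}\ge1-\eta$, some item of $D_0$ has $X_i=b\eta$.

If $b=0$, take $D_0=\varnothing$. In either case, add all items of weight zero to $D_0$.

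**Floors.** Put $\Lambda_\ell=(1+4\eta^{-2})^\ell\ge(\ell+1)/\eta$. For $k=\ell,\dots,0$, put
$$\kappa_k=\kappa(\Lambda_k,\ell),\qquad\Lambda_{k-1}=\Lambda_k+1/\kappa_k.$$
The *floor* of an item $i\notin D_0$ is the largest $k\in\{0,\dots,b\}$ with $q_{i,k}\ge w_i/\kappa_k$.

Call such an item big if it has no floor. In that case
$$1=\sum_kq_{i,k}\le w_i+\sum_{k=0}^bw_i/\kappa_k\le\Lambda_{-1}w_i.$$
So there are at most $\Lambda_{-1}\Lambda_\ell$ big items.

**Grouping.** For the items with floor $k$, the spike levels are the $j\eta$ with $k<j\le\ell$. Let $B_i$ have the law of $X_i$ given $X_i\le k\eta$. Use the mark
$$h_i=\frac{w_i\,\mathbf 1[B_i=k\eta]}{\Pr[B_i=k\eta]}\le\frac{w_i}{q_{i,k}}\le\kappa_k,$$
which has mean $w_i$. By maximality of the floor,
$$\pi_i+\tau_i\le w_i+\sum_{j=k+1}^bw_i/\kappa_j\le\Lambda_kw_i.$$
Thus (2) holds with $\Lambda=\Lambda_k$. Apply Lemma 9 separately for each floor. Since $\sum_{k=0}^b1/\Lambda_k\le\eta$, its error bounds sum over floors to $O(\eta)$.

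**The model.** Let $D$ be the union of $D_0$ and all the remainders, so that $w(D)\le2\eta$. Put $c_D=b\eta$, and $A_i=\min\{X_i,b\eta\}$ for $i\in D$.

For a regular group $g$ with floor $k$, take $A|_g=B|_g$, the representative $I_g$ of Section 5, and $c_g=k\eta$. Let $Z_g$ equal $a-k\eta$ with probability $\lambda_{g,a}$, and $0$ otherwise. Then $\|c\|<1$. The number of groups and the support size of each $Z_g$ are bounded in terms of $\varepsilon$.

**(M1).** By (G2), the probability that some $S_g=0$ is at most $\eta$. If $S_g>0$, then $B_{I_g}=c_g$. In that case, adding $Z_g$ is the same as overwriting by the spike, so $\widetilde W|_g=\widehat X|_g$. Also $A|_D=X|_D$ except with probability at most $w(D)$. Combine these facts with (G3) and $\|W-X\|\le\eta$.

**(M2).** If $S_g>0$, the largest coordinate of $\widetilde W|_g$ is $c_g+Z_g$. Also $\|A|_D\|=c_D$ with probability at least $1-\eta$.

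**(M3).** This follows from $\tau(D)\le w(D)$ and (G4).

**(M4).** We always have $A_{I_g}\le c_g$ for $g\ne D$, and $A_i\le c_D$ for every item $i$. So every unit-demand allocation satisfies
$$x\cdot A\le\sum_{g\ne D}x_{I_g}c_g+\Big(1-\sum_{g\ne D}x_{I_g}\Big)c_D=x^I\cdot c.$$

**Computation in both constructions.** The sequences of thresholds and levels consist of rationals depending only on $\varepsilon$. The weights, profiles and spike probabilities are sums, products and ratios of these and the input numbers, with bit length within the claimed bound. The groups are formed greedily, and the law of $Y$ is a product of boundedly many explicit laws. The pair $(A,I)$ is used only in the analysis. This completes the proof of Proposition 7. ∎

**Size of the constants.** In Section 6, $\ln(1/\delta_{k+1})\le P^{O(1)}(1+\ln(1/\delta_k))^2$. In this section, $\ln\Lambda_{k-1}\le P^{O(1)}\ln\Lambda_k$. Each recursion runs for $P^{O(1)}$ steps, and $P$ is at most doubly exponential in $O(1/\varepsilon)$. Hence $K$ and $f$ are bounded by towers of fixed height.

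## 8. Proof of Theorem 3

An option over merged goods is a priced lottery over sets of items. For a unit-demand buyer, allowing such lotteries does not increase $\mathrm{OPT}$, because he can instead name his favorite item in each set. Theorem 1 therefore gives $C(n,\varepsilon)\le n+K(\varepsilon)$. If only lotteries over single items are allowed, the lifted unit-demand menu still has polynomial size, at most $n+Kn^K$.

For the asymptotic upper bound, fix $\varepsilon'<\varepsilon$. Take a menu with $s\le n+K(\varepsilon')$ options and revenue at least $(1-\varepsilon')\mathrm{OPT}$. Keep the $\lceil s(1-\varepsilon)/(1-\varepsilon')\rceil$ options that earn the most. Types that chose these options pay the same as before, so the revenue is at least $(1-\varepsilon)\mathrm{OPT}$. Letting $n\to\infty$ and then $\varepsilon'\to0$ gives $\limsup_nC(n,\varepsilon)/n\le1-\varepsilon$.

For the lower bound, we use the example of [HN] that separates bundling from separate selling. Let $V_i=m^i$ with probability $m^{-i}$, and $V_i=0$ otherwise. The options $(e_i,m^i)$ earn at least $n\big(1-\frac1{m-1}\big)$.

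Put $\rho=m/(m-1)$. An option of price $p>0$ is bought only if $\sum_iV_i\ge p$, which requires some $V_i\ge p/\rho$. This has probability at most $\rho^2/p$, so each option earns at most $\rho^2$. Letting $m\to\infty$ gives $C(n,\varepsilon)\ge(1-\varepsilon)n$. ∎
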